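\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newcommand{\nc}[1]{\langle #1\rangle}

\title{\large\bfseries SIMPLIFYING HEEGAARD DIAGRAMS OF \boldmath$S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a genus $g$ Heegaard diagram of the 3-sphere with $n$ crossings can be made standard by $2^{O(gn^2)}$ handle slides, without stabilizing. This is an effective form of Waldhausen's theorem. It gives a bound of the same kind on the number of unstable Andrews--Curtis moves needed to trivialize a thickenable balanced presentation of the trivial group.
\end{abstract}

\section{INTRODUCTION}

Every Heegaard diagram of the 3-sphere can be brought to a standard form without changing its genus. We ask how many moves this takes.

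\begin{defin}
Let $\Sigma$ be a closed oriented surface of genus $g\ge1$. A \emph{cut system} is a set of $g$ disjoint simple closed curves with connected complement. A \emph{Heegaard diagram} is a transverse pair $(\alpha,\beta)$ of cut systems, and its \emph{crossings} are the points of $\alpha\cap\beta$. A \emph{handle slide} replaces a curve by its band sum with another curve of the same system, along an arc whose interior misses that system. The diagram is \emph{standard} if $|\alpha_i\cap\beta_j|=\delta_{ij}$.
\end{defin}

\begin{thm}[Waldhausen \cite{Wa}]\label{thm:wald}
Every Heegaard diagram of $S^3$ can be made standard by isotopies and finitely many handle slides.
\end{thm}

Our main result makes this quantitative.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Every genus $g$ Heegaard diagram of $S^3$ with $n$ crossings can be made standard by isotopies and at most $2^{Cgn^2}$ handle slides, through diagrams with at most $2^{Cgn^2}$ crossings.
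\end{thm}

Since $g\le n$, the bound is at most $2^{Cn^3}$. We have not computed $C$, and we do not know whether a polynomial bound holds.

The problem of simplifying these diagrams goes back to Whitehead \cite{Wh}. Volodin, Kuznetsov and Fomenko \cite{VKF} conjectured that the number of crossings can always be reduced monotonically. This is true in genus two \cite{HOT} and false in general \cite{Mo,VK}. Theorem~\ref{thm:wald} and an exhaustive search give a computable bound, but we know of no earlier explicit bound in any genus $g\ge3$.

For triangulations of $S^3$, explicit bounds were found by Mijatovi\'c \cite{Mi} and King \cite{Ki}. They do not answer our question, because their moves change the genus of the associated splitting. We do use Mijatovi\'c's strategy: the Rubinstein--Thompson algorithm supplies a sweepout by spheres of bounded complexity, and this sweepout is converted into local moves that can be counted. We take the sweepout in the form stated by King. Our handling of the spheres descends from Haken's lemma \cite{Ha}, from weak reduction \cite{CG,ST}, and from Rieck's proof of Theorem~\ref{thm:wald} by the method of Rubinstein and Scharlemann \cite{Ri}.

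Theorem~\ref{thm:main} has an algebraic consequence. An \emph{Andrews--Curtis move} on a presentation $\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle$ replaces $r_i$ by $r_i^{-1}$, by $r_ir_j$ with $j\ne i$, or by a conjugate. The presentation is \emph{thickenable} if its 2-complex embeds in a 3-manifold. For thickenable balanced presentations of the trivial group, Lackenby \cite{La} bounded the number of moves needed when new generators may be introduced. He also gave a proof that new generators are unnecessary (see also \cite{Gu}), and observed that this proof appears to yield no bound. We supply one.

\begin{cor}
A thickenable balanced presentation of the trivial group, with $g$ generators and total relator length $n$, can be changed into $\langle x_1,\dots,x_g\mid x_1,\dots,x_g\rangle$ by $2^{O(gn^2)}$ Andrews--Curtis moves.
\end{cor}

\begin{proof}
The 2-complex is contractible, so its regular neighbourhood is a ball by the Poincar\'e conjecture. The handle structure of this ball gives a genus $g$ diagram of $S^3$ with $n$ crossings. The fundamental group of the $\alpha$-handlebody is free on the $x_i$, and $\beta$ represents the conjugacy classes of the $r_i$.

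Apply Theorem~\ref{thm:main}. A slide of $\beta$ changes the relators by boundedly many Andrews--Curtis moves. A slide of $\alpha$ leaves them alone, and changes the basis dual to $\alpha$ by an elementary Nielsen move, up to simultaneous conjugation. At the end the relators agree with this basis up to order, inversion and conjugation. Undoing the Nielsen moves on the relators finishes the proof.
\end{proof}

\section{SWEEPOUTS AND SHORT CURVES}\label{sec:sweep}

A \emph{multicurve} is a finite union of disjoint simple closed curves. Trivial and parallel curves are allowed. If $m$ is a multicurve in a closed surface $H$, let $H_m$ be obtained by cutting along $m$ and collapsing each boundary circle to a point. We call these points \emph{poles}. The \emph{size} of a union of curves in general position is the number of curves plus the number of crossings.

Put $\pi=\pi_1\Sigma$, and let $\nc m$ be the normal closure of $m\subset\Sigma$. We recall some standard facts about compression bodies (see \cite{BV}). The group $N=\nc m$ determines the compression body obtained from $\Sigma\times I$ by attaching 2-handles along $m$ and filling in spheres. Its inner boundary $F(N)$ is the union of the non-spherical components of $\Sigma_m$. The group $\pi/N$ is the free product of their fundamental groups and a free group. A simple curve disjoint from $m$ lies in $N$ exactly when it bounds a disc in $\Sigma_m$. Otherwise its conjugacy class in $\pi/N$ determines its isotopy class in $F(N)$.

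\begin{lem}\label{lem:wave}
Let $a$ and $d$ be transverse multicurves in a closed orientable surface $H$, with $a\cap d\neq\emptyset$. Suppose that each curve of $d$ becomes null-homotopic when discs are attached along $a$. Then some arc $w$ of $d-a$ closes up in $H_a$ to a loop that bounds a disc. Surgery along $w$ replaces one curve of $a$ by two, preserves the normal closure of $a$, and reduces $|a\cap d|$ by two.
\end{lem}

\begin{proof}
A curve of $d$ that meets $a$ traces a closed path in the Bass--Serre tree of the free splitting defined by $a$. This path backtracks. At a backtrack, an arc $w$ returns to the pole it came from as a simple null-homotopic loop, so it bounds a disc. Both surgered curves then bound discs in $H_a$, and the old curve is their band sum.
\end{proof}

We call $w$ a \emph{wave}. The next theorem is all we need from normal surface theory.

\begin{thm}[King \cite{Ki}]\label{thm:king}
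For every triangulation of $S^3$ with $t$ tetrahedra, there is a height function on $S^3$, with just two critical points, for which the 1-skeleton is in Morse position with $2^{O(t^2)}$ critical points.
\end{thm}

Fix a diagram $(\alpha,\beta)$ as in Theorem~\ref{thm:main}, and put $N_\alpha=\nc\alpha$ and $N_\beta=\nc\beta$. Adding $O(n)$ arcs to $\alpha\cup\beta$ cuts $\Sigma$ into discs. So we can fix a triangulation of $\Sigma$ with $O(n)$ triangles whose 1-skeleton $\tau$ meets $\alpha\cup\beta$ transversely in $O(n)$ points.

\begin{prop}\label{prop:chain}
There are a number $L$ with $2n\le L\le 2^{O(n^2)}$, and multicurves $\Gamma_0=\alpha,\Gamma_1,\dots,\Gamma_q,\Gamma_{q+1}=\beta$, with the following properties.
\begin{enumerate}
\item Each $\Gamma_i\cup\Gamma_{i+1}$ can be realized, up to isotopy, as a multicurve in which every curve meets $\tau$ at most $L$ times.
\item Every component of every $\Sigma-\Gamma_i$ has genus at most one.
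\item The curves of the $\Gamma_i$ can be listed, starting with those of $\Gamma_0$ and $\Gamma_{q+1}$, so that the following holds for $1\le i\le q$. Each curve of $\Gamma_i$ lies in the normal closure of the earlier curves of $\Gamma_{i-1}\cup\Gamma_i$, or in that of the earlier curves of $\Gamma_i\cup\Gamma_{i+1}$.
\end{enumerate}
\end{prop}

No bound on $q$, or on the number of curves, will be needed.

\begin{proof}
Write $S^3=U_\alpha\cup(\Sigma\times[0,1])\cup U_\beta$, where $U_\alpha$ and $U_\beta$ are the two handlebodies. Let $\Theta_1=\tau$, let $\Theta_2$ be the graph joining the centre of each triangle to its corners, and let $\Theta_3$ be the dual graph of $\tau$. Each of these graphs cuts $\Sigma$ into discs, and no point lies on all three. Choose a smooth partition of unity $\rho_1,\rho_2,\rho_3$ with $\rho_j^{-1}(0)=\Theta_j$. Lift $\Theta_1,\Theta_2,\Theta_3$ to $\Sigma\times[0,1]$ at the heights $0$, $\rho_1$, $\rho_1+\rho_2$ respectively. The union $\Xi$ of the lifts consists of $\Theta_1\times0$, $\Theta_3\times1$ and three connecting edges for each triangle.

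Take disjoint ball neighbourhoods of the discs bounded by $\alpha\times0$ and $\beta\times1$. In each ball, replace $\Xi$ by the cone on its endpoints. The resulting graph lies in the 1-skeleton of a triangulation with $O(n)$ tetrahedra, so Theorem~\ref{thm:king} applies to it. Now restore the contents of each ball near its cone point, with the disc horizontal and the surface vertical along its boundary. If the cone has $k$ edges, the two sets of endpoints must be joined by some braid in a spherical shell. Any such braid can be drawn with $O(k)$ critical points, by leading its strands into a vertical cylinder and braiding monotonically there. The same device handles smoothing at the other vertices.

We obtain a smooth Morse function $h$ on $S^3$ with two critical points. It has $2^{O(n^2)}$ critical points on the edges of $\Xi$, all interior and nondegenerate. The curves $\alpha\times0$ and $\beta\times1$ are regular level curves of $h$ on their respective surfaces.

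For $t\in[0,1]$, let $\Sigma^t$ be the graph of the function
\[
(1-\epsilon)\sum_{j=1}^3\lambda_j(t)\rho_j+\epsilon t ,
\]
where $\lambda_j$ increases smoothly from $0$ to $1$ during the $j$-th third of $[0,1]$. These surfaces foliate $\Sigma\times[0,1]$. Regard $h_t=h|\Sigma^t$ as a function on $\Sigma$. During the $j$-th third, the copy of $\Theta_j$ in $\Sigma^t$ is $C^2$-close to its lift in $\Xi$. So for small $\epsilon$, every level set of $h_t$ meets $\Theta_j$ in $2^{O(n^2)}$ points. Push the arcs of any finite family of regular level curves towards the boundaries of the faces of $\Theta_j$. Each curve then meets $\tau$ at most $L=2^{O(n^2)}$ times.

These properties survive a small perturbation of $h$, up to isotopy of $\alpha$ and $\beta$. We may therefore assume that $h_t$ is a generic path of functions \cite{Ce}. A level set of $h_t$ then contains at most two nondegenerate critical points, or a single birth or death. Hence it has a neighbourhood whose components have genus at most one. By compactness there is $\delta>0$ such that all components of all sets $h_t^{-1}[u,u+\delta]$ have genus at most one.

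Choose finitely many generic values of $h$ that divide its range into intervals shorter than $\delta$. Let $S$ be the union of the corresponding level spheres. Only finitely many $\Sigma^t$ are tangent to $S$. Choose other times $0=t_1<\dots<t_q=1$ that separate the times of tangency, and put $\Gamma_i=S\cap\Sigma^{t_i}$. Property 2 holds by the choice of $\delta$. Property 1 holds because $\Gamma_i$ and $\Gamma_{i+1}$ are both isotopic to unions of regular level curves of a single $h_t$.

For property 3, choose a base point on each sphere of $S$. Each curve bounds a disc in $S$ that misses the base points. List the curves in an order compatible with inclusion of these discs. Cut the disc of a curve $c\subset\Gamma_i$ along all the curves, and let $P$ be the piece adjacent to $c$. It is planar, and its other boundary curves precede $c$. If $P$ lies between $\Sigma^{t_i}$ and a neighbouring surface, projecting it to $\Sigma$ gives the claim. Otherwise $P$ lies in a handlebody, say $U_\alpha$. Then $i=1$, and $c$ is disjoint from $\alpha$ by property 1, so $c\in N_\alpha$.
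\end{proof}

We call a union of curves in $\Sigma$ \emph{short} if its size and its number of intersections with $\tau$ are $L^{O(1)}$. A group $\nc m$ is \emph{short} if $m$ can be chosen short. Every short object below comes from $O(g)$ curves of Proposition~\ref{prop:chain} by a bounded number of constructions, so all the exponents are absolute. Two short objects can be isotoped within the triangles so that their union is short.

\begin{defin}
A \emph{marking} of $\Sigma_m$ is a union of simple curves, missing the poles, that forms a chain of $2k$ curves on each component of genus $k$. Thus consecutive curves meet once, and all other pairs are disjoint. A marking of $F(N)$ is \emph{short} if it is isotopic to a marking $G$ of some $\Sigma_m$ with $\nc m=N$ and $m\cup G$ short.
\end{defin}

A marking cuts each non-spherical component into a single disc.

\begin{lem}\label{lem:short}
\begin{enumerate}
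\item If $m$ is a short multicurve, then $\Sigma_m$ has a marking $G$ with $m\cup G$ short.
\item Curves from two short markings of $F(N)$ have geometric intersection number $L^{O(1)}$ in $F(N)$.
\item If $N\subset N'$ are short, there is a short multicurve $m\cup a$ with $\nc m=N$ and $\nc{m\cup a}=N'$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The surface $\Sigma_m$ inherits a triangulation with $L^{O(1)}$ triangles. A connected orientable surface with $r$ triangles has a canonical system of generating loops, each of length $O(r)$ \cite{LPVV}. The curves of the usual chain are words of bounded length in these loops.

2. Let the curves be $c\subset\Sigma_m$ and $c'\subset\Sigma_{m'}$, both in the component $F$ of $F(N)$. The compression body is homotopy equivalent to $\Sigma_m$, with its spheres filled in and with an arc joining each pair of poles. Retract this space onto $F$, sending every other component to a point and each arc to a path that meets $c$ at most once. The image of $c'\subset\Sigma$ is a loop in the correct homotopy class in $F$. It meets $c$ at most $|c\cap c'|+|m\cap c'|$ times.

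3. Start with short multicurves $m$ and $a$ generating $N$ and $N'$. Surger $a$ along waves of $m$ until the two are disjoint. This takes at most $|a\cap m|$ surgeries, and each adds at most $2|m\cap\tau|$ intersections with $\tau$.
\end{proof}

\section{OUTLINE OF THE PROOF}

A Heegaard diagram describes a handle decomposition in which the 1-handles come before the 2-handles. We shall change the handles and their order until every intermediate surface is a union of spheres and tori. The diagram is then triangular, and it simplifies monotonically.

Proposition~\ref{prop:chain} tells us which changes to make. Compressing along its curves in the given order produces only $O(g^2)$ genuine weak reductions. Every intermediate surface is of the form $F(N)$ for a short group $N$.

Following one weak reduction by handle slides raises the size of the diagram to a fixed power. Doing so $O(g^2)$ times would give a bound doubly exponential in $g^2$. To avoid this we tighten the diagram after each weak reduction. It consists of $O(g)$ blocks of size $L^{O(1)}$, glued along closed surfaces, and an isotopy of a gluing map changes it only by handle slides. By Lemma~\ref{lem:short}, each gluing map is isotopic to one that costs a factor of $L^{O(1)}$. So the size can be brought back to $L^{O(g)}$ every time.

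Section~\ref{sec:layer} develops the moves, and Section~\ref{sec:thin} carries out the weak reductions.

\section{HANDLE SLIDES AND LAYERED DIAGRAMS}\label{sec:layer}

It is convenient to let $\alpha$ and $\beta$ be arbitrary multicurves with normal closures $N_\alpha$ and $N_\beta$. A \emph{step} adds one curve to such a multicurve, or deletes one, keeping this property. Isotopies are not counted. A band sum takes two steps.

\begin{lem}\label{lem:steps}
If two Heegaard diagrams are joined by $T$ steps through pairs of size at most $s$, then they are joined by at most $2gT$ handle slides through diagrams with $O(gs)$ crossings.
\end{lem}

\begin{proof}
Keep a cut system inside each multicurve. When a step deletes one of its curves $c$, the remaining curves span the same subspace of $H_1(\Sigma;\mathbb Q)$. So one of them, $c'$, can replace $c$. In the planar surface obtained by cutting along the old system, $c'$ separates the two copies of $c$. On one side of $c'$, join the copy of $c$ to the other boundary circles by disjoint arcs. Using a spanning tree of the regions, we can make each arc cross the opposite multicurve at most $s$ times. Sliding along these arcs turns $c$ into $c'$.
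\end{proof}

\begin{defin}
A \emph{layered diagram} is a finite sequence of \emph{layers} in general position on $\Sigma$. Each is an $\alpha$-layer, a $\beta$-layer or a marking layer. For each gap in the sequence, including its two ends, let $m$ be the union of the $\beta$-layers before the gap and the $\alpha$-layers after it. We require that:
\begin{enumerate}
\item $m$ is a multicurve;
\item $\nc m=N_\alpha$ at the first gap and $\nc m=N_\beta$ at the last;
\item each marking layer is a marking of the surface $\Sigma_m$ at its position.
\end{enumerate}
We call $\Sigma_m$ the \emph{level} of the gap and $\nc m$ its \emph{group}. The \emph{size} of the diagram is the size of the union of all layers.
\end{defin}

Steps always refer to the union of the $\alpha$-layers and the union of the $\beta$-layers. If a layered diagram has size at most $s$, where $s\ge L$, we call a change \emph{cheap} when it takes $s^{O(1)}$ steps and keeps the size $s^{O(1)}$. A bounded number of cheap changes is cheap. Every statement below has a mirror image, obtained by reversing the order and exchanging $\alpha$ with $\beta$.

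Fix a gap. The earlier layers form a graph $X$ on its level, in which the $\beta$-curves appear as poles. The later layers form a graph $Y$, in which the $\alpha$-curves appear as poles. Neither graph meets the poles of the other. We recover $\Sigma$ by blowing up the poles to circles and identifying these in pairs. To \emph{reglue} is to move one of the two graphs by a generic isotopy of the level, carrying its identifications along.

\begin{lem}\label{lem:reglue}
Regluing produces another layered diagram on $\Sigma$. It preserves the group $N$ of every gap and the isotopy class in $F(N)$ of every marking. It preserves the crossings among the earlier layers and among the later layers. It takes at most two steps each time a pole of one graph crosses an edge of the other.
\end{lem}

\begin{proof}
The poles stay distinct, so the reconstructed surfaces form a continuous family, which we identify with $\Sigma$. Except when a pole crosses an edge, all curves move by isotopy. Suppose a pole of $Y$ crosses an edge of $X$. The curve containing that edge is replaced by its band sum with an $\alpha$-curve $c$ from a later layer. Now $c$ belongs to the multicurve $m$ of every earlier gap. So the groups and markings at those gaps are unchanged, and at later gaps nothing happens. A pole of $X$ is treated in the same way.
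\end{proof}

Additional curves drawn on the level can be carried along as part of either graph. Their classes modulo the group of the gap do not change.

Most of our regluings have the following form. Let $\Omega$ be a disc in the level, and let $w\subset\partial\Omega$ be an arc containing $Y\cap\partial\Omega$. To \emph{clear $Y$ from $\Omega$ towards $w$} is to replace $Y\cap\Omega$ by a tiny copy of itself, lying near $w$ and missing $X$. The copy is joined to the points of $Y\cap w$ by arcs that run closely parallel to $w$. When $w$ is not specified, it is almost all of $\partial\Omega$. We can clear $X$ in the same way.

\begin{lem}\label{lem:clear}
If the diagram has size at most $s$ and $\partial\Omega$ meets $X\cup Y$ in $s^{O(1)}$ points, then clearing can be done by a cheap regluing.
\end{lem}

\begin{proof}
Let $Y'$ be the cleared graph. It is the image of $Y$ under a homeomorphism supported in $\Omega$. The part of $X\cup Y\cup Y'$ in $\Omega$ extends to a triangulation of $\Omega$ with $s^{O(1)}$ triangles and no chords. By Tutte's theorem \cite{Tu}, we can identify $\Omega$ with a convex polygon in which all edges are straight.

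Contract $Y\cap\Omega$ by homotheties towards a generic point, joining it to $\partial\Omega$ by radial segments, until the contracted copy of $\Omega$ misses $X$. Inside this copy, isotope the contracted $Y$ to the contracted $Y'$ by Alexander's trick. Then expand again. The moving graph has $s^{O(1)}$ segments during each homothety, and each pole crosses each segment at most once.
\end{proof}

In our applications $\partial\Omega$ runs parallel to curves already present, so the hypothesis is automatic.

\begin{lem}\label{lem:steinitz}
Let $G$ and $G'$ be markings of the same surface whose union has size $s$. There is an isotopy of $G'$, made of $O(s^2)$ triangle moves and bigon removals, after which any two curves meet minimally.
\end{lem}

\begin{proof}
If two curves do not meet minimally, they bound a bigon. Choose one that is innermost among all pairs of curves. Every other arc in it runs from one side to the other, and two such arcs cross at most once. By Steinitz's lemma \cite[\S13.1]{Gr}, a bigon of this kind that is not empty contains a triangular face adjacent to one of its sides. So $O(s)$ triangle moves empty it, and it can then be removed. Two curves of one marking never bound a bigon, and three never cross pairwise. Hence each move can be made by an isotopy of $G'$ alone.
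\end{proof}

The next two lemmas let us introduce new handles and set aside trivial ones.

\begin{lem}\label{lem:add}
Let an $\alpha$-layer $a$ have group $N'$ before it, and level $H$ and group $N$ after it. Let $Z$ be a union of curves on $H$, missing the poles and counted in the size. Let $d\subset Z$ be a multicurve whose curves lie in $N'$.

After a cheap change, which modifies $a$, we can insert $d$ as an $\alpha$-layer directly after $a$. The old groups, the classes of the markings and the classes of $Z$ modulo $N$ are preserved. So are the crossings among the layers before $a$, and the crossings among $Z$ and the layers after $a$.
\end{lem}

\begin{proof}
Work on the level $H_a$ before $a$, and count $Z$ as part of $Y$. Let $s$ be the initial size. The components of the space obtained by attaching discs to $H$ along $a$ carry free factors of $\pi/N'$. So Lemma~\ref{lem:wave} applies to $a$ and $d$.

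If they meet, take a wave $w$ bounding a disc $\Omega$ in $H_a$. Clear $X$ from a slightly larger disc, towards an arc parallel to $w$. This removes all points of $X\cap d$ in $\Omega$ and creates no new ones. Each point of $X\cap w$ that disappears contributes at most $s$ new points to $X\cap Y$.

Now $\Omega$ misses $X$, and in particular contains no $\beta$-poles. The two curves obtained by surgery along $w$ therefore miss all earlier layers. They also lie in the normal closure of $a$ and the later $\alpha$-layers. Add them to $a$, and delete the curve that was surgered. This changes no group. It reduces $|a\cap d|$ and adds at most $2s$ crossings between $a$ and the later curves.

There are at most $s$ rounds, and at most $s$ points of $X\cap d$ disappear in all. So the size after each round is $O(s^2)$, and the whole process is cheap by Lemma~\ref{lem:clear}.

When $a\cap d=\emptyset$, the curves of $d$ bound discs in $H_a$. Choose these to be nested or disjoint, and clear $X$ from neighbourhoods of the outermost ones. As before, $d$ now misses all earlier layers and lies in the normal closure of $a$ and the later $\alpha$-layers. So it can be inserted.
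\end{proof}

Call an $\alpha$- or $\beta$-layer \emph{idle} if the groups on its two sides are equal.

\begin{lem}\label{lem:idle}
After a cheap regluing directly after an idle $\alpha$-layer, that layer can be moved to the end of the sequence. The groups and the classes of the markings are preserved.
\end{lem}

\begin{proof}
The curves of the layer bound discs in the level after it. Choose these to be nested or disjoint, and clear $Y$ from neighbourhoods of the outermost ones. The curves now miss all later layers and lie in the normal closure of the earlier $\beta$-layers. So they can be added to the multicurve $m$ of every later gap without changing its group.
\end{proof}

Likewise an idle $\beta$-layer can be moved to the beginning. We call the curves moved in this way \emph{spectators}. They cross no other curve. We always delete inessential spectators, and all but one from each parallel family of the same type. This changes no group and leaves at most $3g$ spectators of each type.

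\section{THE THINNED DIAGRAM}\label{sec:thin}

We first describe the thinning process in terms of groups alone.

\begin{defin}
A \emph{zigzag} of length $\ell$ is a sequence of short groups
\[
N_\alpha=K_0\supsetneq K_1\subsetneq K_2\supsetneq\dots\subsetneq K_\ell=N_\beta .
\]
The terms of odd index are \emph{thick}.
\end{defin}

A sequence of short groups from $N_\alpha$ to $N_\beta$, in which neighbours are comparable by inclusion, has a \emph{reduction}. This is the zigzag obtained by omitting repetitions and the interior terms of monotone runs.

Suppose that $K_i$ is thick and that $m\cup d\cup e$ is a short multicurve with $\nc m=K_i$. Suppose also that $d$ and $e$ are non-empty, with their curves in $K_{i-1}-K_i$ and $K_{i+1}-K_i$ respectively. The corresponding \emph{weak reduction} replaces $K_i$ by the three terms
\[
\nc{m\cup d}\subset\nc{m\cup d\cup e}\supset\nc{m\cup e}
\]
and then reduces.

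\begin{prop}\label{prop:zigzag}
Fewer than $4g^2$ weak reductions take $N_\alpha\supset1\subset N_\beta$ to a zigzag in which every component of every $F(K_i)$ is a torus. All zigzags on the way have length less than $4g$.
\end{prop}

\begin{proof}
Go through the list of Proposition~\ref{prop:chain}, selecting one curve at a time. We start with $\Gamma_0$ and $\Gamma_{q+1}$ selected. Let $N_i$ be the normal closure of the selected curves of $\Gamma_i$, and put $M_i=N_iN_{i+1}$. Each of these groups is short, since it is generated by at most $3g$ of the curves. Property 1 gives $M_0=N_\alpha$ and $M_q=N_\beta$ at all times. Consider the reduction of
\[
M_0\supset N_1\subset M_1\supset\dots\supset N_q\subset M_q .
\]
At the start it is $N_\alpha\supset1\subset N_\beta$. At the end it has the required form, by property 2.

Suppose we select $c\subset\Gamma_i$. By property 3 and symmetry, we may assume that $c\in M_{i-1}$. Then only $N_i$ and $M_i$ can change, each by adjoining $c$. If $c\in N_i$, nothing changes. If $c\notin N_i$ and $N_i=M_i$, the sequence is monotone from $M_{i-1}$ to $N_{i+1}$ both before and after, so its reduction is unchanged.

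In the remaining case $N_i$ is a thick term of the reduction. Let $m$ consist of the selected curves of $\Gamma_i$, let $d=c$, and let $e$ consist of the selected curves of $\Gamma_{i+1}$ that are not in $N_i$. After discarding redundant curves, $m\cup d\cup e$ is short. The new $N_i$ and $M_i$ are $\nc{m\cup d}$ and $\nc{m\cup d\cup e}$. The old $M_i=\nc{m\cup e}$ can be inserted after them without affecting the reduction. So the change is a weak reduction.

To count these, let $\kappa(N)$ be the sum of $2\,\mathrm{genus}-1$ over the components of $F(N)$. Surgery on an essential curve lowers $\kappa$ by $2$ if the curve is non-separating in a component of genus at least two, and by $1$ otherwise. By Lemma~\ref{lem:short}(3), $\kappa$ strictly decreases when the group increases. For $r=1,2$ put
\[
E_r=\sum_j\bigl|\kappa(K_j)^r-\kappa(K_{j+1})^r\bigr| .
\]
These sums make sense for unreduced sequences and are unaffected by reduction.

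In one of our weak reductions, let $k,x,y,z$ be the values of $\kappa$ on the groups of $m$, $m\cup d$, $m\cup e$ and $m\cup d\cup e$. Surgery on the single curve $d$ lowers $\kappa$ at least as much in $\Sigma_m$ as in $\Sigma_{m\cup e}$. Hence $x+y\le k+z$. Since $0\le x,y<k$, it follows that $x^2+y^2<k^2+z^2$. The weak reduction lowers $E_r$ by $2(k^r+z^r-x^r-y^r)$. So $E_1$ never increases, and $E_2$ drops by at least $2$. Initially $E_r=2(2g-1)^r$, and the length of a zigzag is at most $E_1$.
\end{proof}

We now follow these weak reductions with layered diagrams. Let $N\subsetneq N'$ be short. By Lemma~\ref{lem:short} we can choose a multicurve $m\cup a$ with $\nc m=N$ and $\nc{m\cup a}=N'$, a marking $G$ of $\Sigma_m$, and a marking $G'$ of $\Sigma_{m\cup a}$, with short union. We take $a$ minimal, so that none of its curves can be omitted. Call $G'\cup a\cup G\subset F(N)$ a \emph{model} for this inclusion.

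A \emph{block} is a copy of a model forming three consecutive layers. Their order is $G',a,G$ if $a$ is an $\alpha$-layer, and $G,a,G'$ if it is a $\beta$-layer. A block has size $L^{O(1)}$ and its markings are short. A layered diagram \emph{realizes} a zigzag if, apart from spectators, it consists of blocks $B_1,\dots,B_\ell$, where $B_j$ has group $K_{j-1}$ before it and $K_j$ after it.

\begin{lem}\label{lem:draw}
Suppose a layered diagram of size at most $s$, where $s\ge L$, has a short marking $G$ on a level with group $N$. Let $Z$ be a union of curves on the non-spherical components of $\Sigma_m$, where $\nc m=N$ and $m\cup Z$ is short. Then an isotopic copy of $Z\subset F(N)$ can be drawn on this level, missing the poles, with total size $s^{O(1)}$.
\end{lem}

\begin{proof}
Choose a marking $G_Z$ of $\Sigma_m$ whose union with $m\cup Z$ is short. Clear $Z$ from the discs complementary to $G_Z$, so that it lies in a thin neighbourhood of $G_Z$. By Lemmas~\ref{lem:short}(2) and \ref{lem:steinitz}, we can place $G_Z$ on the level so that it meets $G$ in $L^{O(1)}$ points. The same then holds for $Z$. Finally clear $Z$ from the discs complementary to $G$. It now meets the layers only along $L^{O(1)}$ arcs parallel to $G$, each of which has $O(s)$ crossings.
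\end{proof}

\begin{lem}\label{lem:follow}
Suppose a layered diagram realizes a zigzag. Given a weak reduction, there is a cheap change after which it realizes the new zigzag.
\end{lem}

\begin{proof}
Write $K_d$, $K_{de}$ and $K_e$ for the three groups that replace $K_i$. Choose markings $G_d$ of $\Sigma_{m\cup d}$ and $G_e$ of $\Sigma_{m\cup e}$ so that $Z=G_d\cup d\cup e\cup G_e$ is short. Draw $Z$ on the level between $B_i$ and $B_{i+1}$, using Lemma~\ref{lem:draw}. Erase the two old markings there. The $\alpha$-layer $a$ of $B_i$ is now adjacent to the $\beta$-layer $b$ of $B_{i+1}$.

Insert $d$ by Lemma~\ref{lem:add}, and then $e$ by its mirror image. Both operations move $Z$ as a whole, so $d$ and $e$ stay disjoint. Inserting the markings too, we get consecutive layers $a,G_d,d,e,G_e,b$. Since $d\cap e=\emptyset$, we may exchange these two layers to obtain
\[
a,\ G_d,\ e,\ d,\ G_e,\ b .
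\]
The groups here are $K_{i-1},K_d,K_{de},K_e,K_{i+1}$.

Turn the idle layers among $a,e,d,b$ into spectators, by Lemma~\ref{lem:idle}. Merge successive remaining layers of the same type, erasing any markings between them. The groups now form the new zigzag. Each of its thick terms is $K_d$, $K_e$ or an old thick term, so its level still carries a short marking. Apart from spectators, at most four of the $\alpha$- and $\beta$-layers do not belong to intact blocks.

Let $a_0$ be one of these, say an $\alpha$-layer. The group after it is thick. So we can draw a model $G'\cup a_1\cup G$ for its inclusion of groups on the level after it. Insert $a_1$ by Lemma~\ref{lem:add}, with $G'$ and $G$ on either side. The layer $a_0$ is now idle, and we turn it into spectators. None of these regluings takes place inside a block, so all blocks stay intact. After treating the other layers in the same way, erase the markings that belong to no block.

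We have made a bounded number of cheap changes.
\end{proof}

The last lemma prevents the growth in size from accumulating.

\begin{lem}\label{lem:tight}
Suppose a layered diagram of size at most $s$ realizes a zigzag of length $\ell$. It can be reglued to one of size $L^{O(\ell)}$, which realizes the same zigzag. The number of steps and all intermediate sizes are $(sL^\ell)^{O(1)}$.
\end{lem}

\begin{proof}
For $k=1,\dots,\ell-1$ in turn, we reglue at the gap between $B_k$ and $B_{k+1}$. Let $x_k$ be the size of the union of the earlier layers when we reach this gap, so that $x_1=L^{O(1)}$. The union of the later layers still has size at most $s$, because all previous regluings moved it as a whole.

Let $G\subset X$ be the last marking of $B_k$, and let $G'\subset Y$ be the first marking of $B_{k+1}$. Clear $X$ from the discs complementary to a thin neighbourhood of $G$. Then do the same for $Y$ and $G'$. On each spherical component, clear $Y$ from the complement of a small disc that misses both graphs, so that $X$ and $Y$ become disjoint there.

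On the other components, $X$ now consists of $G$, some tiny graphs, and $O(x_k)$ arcs that follow $G$. Each arc passes any point of $G$ at most twice. Similarly $Y$ has $O(s)$ arcs following $G'$, and only $L^{O(1)}$ of them belong to $B_{k+1}$.

Apply Lemma~\ref{lem:steinitz}, carrying $Y$ along with $G'$. Each move passes part of one thin neighbourhood across the other, so its cost is polynomial in the sizes of $X$ and $Y$. At the end $|G\cap G'|=L^{O(1)}$ by Lemma~\ref{lem:short}(2), and $X$ meets $Y$ only near these points. Therefore
\[
x_{k+1}\le L^{O(1)}x_k ,
\]
and the whole diagram has size at most $L^{O(1)}x_ks$. By induction $x_k\le L^{O(k)}$. Thus every stage is a cheap change of a diagram of size at most $sL^{O(\ell)}$, and the final size is at most $x_\ell+3g$.
\end{proof}

\section{CONCLUSION OF THE PROOF}

Place two copies of a short marking of $\Sigma$ between the original $\alpha$ and $\beta$. This gives a layered diagram of size $L^{O(1)}$ that realizes $N_\alpha\supset1\subset N_\beta$. For each weak reduction of Proposition~\ref{prop:zigzag}, apply Lemma~\ref{lem:follow} and then Lemma~\ref{lem:tight}. Each round ends with size $L^{O(g)}$, with a constant that does not depend on the round. So each round takes $L^{O(g)}$ steps, and there are fewer than $4g^2$ rounds.

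Every level of the final diagram is a union of spheres and tori. The multicurve of each block is minimal, so it consists of one essential curve on each of some of the tori. Reading the blocks in order, each $\alpha$-curve turns a sphere into a torus. That torus is untouched until a $\beta$-curve turns it back into a sphere. Number the tori $T_1,T_2,\dots$ in order of appearance, and let $\alpha_i$ and $\beta_i$ be the curves that create and destroy $T_i$.

Regard $T_i$, less its poles, as a subsurface of $\Sigma$. It contains a curve that meets $\alpha_i$ once and misses $\alpha_j$ for $j>i$. So the $\alpha_i$ are independent in homology. The spectators bound discs in both handlebodies, so they are null-homologous in $\Sigma$. Hence there are exactly $g$ curves $\alpha_i$, and they form a cut system. The same holds for the $\beta_i$. We delete the spectators, which takes at most $6g$ steps.

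We claim that
\begin{equation}\label{eq:tri}
\beta_i\cap\alpha_j=\emptyset\qquad\text{for } j>i .
\end{equation}
If $\beta_i$ comes before $\alpha_j$, this is part of the definition of a layered diagram. Otherwise $T_i$ and $T_j$ are distinct components of the level just after $\alpha_j$. They are then disjoint subsurfaces of $\Sigma$, containing $\beta_i$ and $\alpha_j$ respectively.

Since $H_1(S^3)=0$, it follows from (\ref{eq:tri}) that $\alpha_i$ and $\beta_i$ have algebraic intersection number $\pm1$. The curve $\beta_1$ meets only $\alpha_1$. If it does so more than once, some arc of $\beta_1-\alpha_1$ has both ends on the same side of $\alpha_1$. Surger $\alpha_1$ along this arc. One of the two resulting curves completes $\alpha_2,\dots,\alpha_g$ to a cut system. Its crossings form a proper subset of those of $\alpha_1$, so using it in place of $\alpha_1$ preserves (\ref{eq:tri}). Repeat until $|\alpha_1\cap\beta_1|=1$.

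Now remove the other crossings on $\alpha_1$, nearest first, by sliding the other $\beta$-curves over $\beta_1$ along $\alpha_1$. This creates no new crossings. The pair $\alpha_1,\beta_1$ is then disjoint from all other curves, and we go on to $\alpha_2,\beta_2$. Each of these operations takes two steps and lowers the number of crossings. So we reach a standard diagram after $L^{O(g)}$ further steps.

Altogether we have made $L^{O(g)}$ steps, through pairs of size $L^{O(g)}$. Lemma~\ref{lem:steps} converts them into handle slides. As $L=2^{O(n^2)}$, this proves Theorem~\ref{thm:main}. \qed

\end{document}
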